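\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bE}{\mathbb E}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Approximately multiplicative maps on $C^*$-algebras]{Approximately multiplicative maps on $C^*$-algebras and Johnson's stability problem}
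\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Johnson's stability problem for maps from a $C^*$-algebra $A$ into $B(H)$.
If $\phi\colon A\to B(H)$ is linear, $\|\phi\|\leq K$, and $\|\phi(a)\phi(b)-\phi(ab)\|\leq\delta\|a\|\|b\|$, then $\phi$ lies within $C\delta$ of a homomorphism, where $C$ depends only on $K$.
The algebra need not be nuclear, and the map need not preserve adjoints or be completely bounded.

The proof has two parts.
By averaging along a random walk on a unitary group, we first move $\phi$ to a completely bounded map.
A second average produces an approximate dilation to a $*$-representation.

As an application, every approximate derivation from a $C^*$-algebra into $B(H)$ is close to an inner derivation, with a universal linear estimate.
\end{abstract}

\maketitle

\section{Introduction}

A bounded linear map $\phi\colon A\to B$ between Banach algebras is {\sl approximately multiplicative} if its {\sl defect}
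\[
 \df(\phi)=\sup\{\|\phi(a)\phi(b)-\phi(ab)\|\colon \|a\|,\|b\|\leq1\}
\]
is small.
Small perturbations of homomorphisms are the obvious examples, and Johnson \cite{Joh88} raised the problem of deciding when there are no others.
He called the pair $(A,B)$ {\sl AMNM} if for all $K,\varepsilon>0$ there is $\delta>0$ such that every $\phi$ with $\|\phi\|\leq K$ and $\df(\phi)\leq\delta$ is within $\varepsilon$ of a homomorphism.
He proved this when $A$ is amenable and $B$ is a dual Banach algebra.
By \cite{Haa83a}, his theorem covers maps from nuclear $C^*$-algebras into $B(H)$.
Johnson also treated $A=B=B(H)$ for separable $H$, and Choi, Horv\'ath and Laustsen \cite{CHL22} extended that result to algebras of operators on many Banach spaces.
For groups, Kazhdan \cite{Kaz82} proved that approximate unitary representations of an amenable group are close to representations.
This fails for every group containing $\mathbb F_2$; see \cite{BOT13}.

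The exact homomorphisms from a $C^*$-algebra into $B(H)$ are the subject of Kadison's similarity problem \cite{Kad55}, which asks whether the bounded ones are similar to $*$-representations.
Haagerup \cite{Haa83b} settled the cyclic case and the case of algebras without traces, and Christensen \cite{Chr86} settled the case of factors with property $\Gamma$.
In September 2026, preprints of OpenAI gave a positive solution in general \cite{OA26a} and proved that the higher Hochschild cohomology groups $H^n(M,M)$ of a von Neumann algebra vanish \cite{OA26b}.
This leaves the following case of Johnson's problem.

\begin{question}\label{ques}
Is $(A,B(H))$ an AMNM pair for every $C^*$-algebra $A$?
\end{question}

To our knowledge the question was open even for the reduced $C^*$-algebra and the von Neumann algebra of $\mathbb F_2$.
Compactness does not reduce it to the similarity theorem.
A sequence of maps with defects tending to zero gives a homomorphism on an ultrapower of $H$, and the difficulty is to lift that homomorphism.
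We answer Question~\ref{ques} with a linear rate that is uniform in $A$ and $H$.

\begin{theorem}[Theorem~\ref{thm main}]\label{thm intro}
For every $K\geq1$ there is a constant $C$ with the following property.
Suppose $A$ is a $C^*$-algebra and $\phi\colon A\to B(H)$ is linear with $\|\phi\|\leq K$.
Then there exist a $*$-homomorphism $\pi\colon A\to B(H)$ and an invertible $S\in B(H)$ such that
\[
 \|S\|\|S^{-1}\|\leq C\quad\text{and}\quad\|\phi-S^{-1}\pi(\cdot)S\|\leq C\df(\phi).
\]
\end{theorem}

The case $\df(\phi)=0$ is the similarity theorem of \cite{OA26a}.
Our proof does not assume it.
The main step is the following approximation theorem.

\begin{theorem}[Theorem~\ref{thm cb}]\label{thm intro-cb}
Suppose $M$ is a properly infinite or type $\mathrm{II}_1$ von Neumann algebra with separable predual, $H$ is separable, and $\phi\colon M\to B(H)$ is normal with $\|\phi\|\leq K$, where $K\geq 1$.
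Then there is a normal map $\psi$ with $\|\psi\|_{\cb}\leq8K^3$ and $\|\psi-\phi\|\leq2K\df(\phi)$.
\end{theorem}

The map $\psi$ is obtained from averages of $\phi(g^*)\phi(gxh^*)\phi(h)$ over isometries $g$ and $h$.
Only two multiplications are involved, so the error does not grow when $g$ and $h$ are long products.
If $M$ is properly infinite, a row $r$ of isometries with orthogonal ranges turns a matrix $a$ into the single element $v=rar^*$, which satisfies $vr=ra$.
For a finite algebra we construct a substitute in the ultrapower: rows $y,z$ and an element $v$ of norm at most $2$ such that $vz$ is close to $ya$ (see Theorem~\ref{thm rows}).
The entries of $y$ and $z$ are combinations of words that end in free unitaries.
When these unitaries are long paths of a random walk, the averaged map cannot distinguish one word from another.

Several ingredients come from earlier work.
The treatment of properly infinite algebras follows an idea of Haagerup \cite{Haa83b}, and that of hyperfinite algebras is the usual averaging over amenable groups, as in \cite{Joh88,Kaz82}.
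Free unitaries are supplied by Popa's theorem \cite{Pop95,Pop14}, and our norm estimates use the splitting into creation and annihilation operators familiar from \cite{RX06}.
The step distribution is built scale by scale, in the manner of Kaimanovich and Vershik \cite{KV83}.
For harmonic operators attached to a finite von Neumann algebra see Das and Peterson \cite{DP22}.
As far as we know, free independence and random walks on unitary groups are also among the tools of \cite{OA26a,OA26b}, and we claim no priority for their use in the exact setting.

Section~\ref{sec pre} fixes notation and states the results that we quote.
Section~\ref{sec aux} introduces approximate dilations and constructs the random walk.
The rows $y$ and $z$ are built in Section~\ref{sec rows}.
We prove Theorem~\ref{thm intro-cb} in Section~\ref{sec cb} and Theorem~\ref{thm intro} in Section~\ref{sec rep}.
Section~\ref{sec app} contains two applications.

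\section{Preliminaries}\label{sec pre}

\subsection{Bounded and completely bounded maps}
Let $K\geq1$ and $\delta\geq0$.
A {\sl $(K,\delta)$-map} is a linear map $\phi$ from a $C^*$-algebra into $B(H)$ with $\|\phi\|\leq K$ and $\df(\phi)\leq\delta$.
Such a map satisfies
\begin{equation}\label{equ three}
 \|\phi(y)\phi(x)\phi(z)-\phi(yxz)\|\leq2K\delta\|y\|\|x\|\|z\|.
\end{equation}
The letter $C$ denotes constants that depend only on $K$ and may change from line to line.
We write $X\approx Y$ for $\|X-Y\|\leq C\delta$.
The $k$-th matrix amplification of a linear map $T$ is denoted by $T^{(k)}$, so that $\|T^{(k)}\|\leq k\|T\|$.
We use three standard facts.

\begin{enumerate}[(F1)]
\item A completely bounded map $T$ from a unital $C^*$-algebra $A$ into $B(H)$ has the form $V\pi(\cdot)W$, where $\pi$ is a unital $*$-representation, $\|V\|\leq1$ and $\|W\|\leq\|T\|_{\cb}$ \cite[Chapter 8]{Pau02}.
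If $A$ is a von Neumann algebra with separable predual, $T$ is normal and $H$ is separable, then $\pi$ can be taken normal and on a separable space.
\item Let $\pi\colon A\to B(H)$ be a unital $*$-representation.
Every completely bounded derivation relative to $\pi$ has the form $[T,\pi(\cdot)]$, and $\|[T,\pi(\cdot)]\|_{\cb}=2\dist(T,\pi(A)')$ for every $T\in B(H)$ \cite{Chr82}.
\item Let $M$ have a faithful normal tracial state, let $T\colon M\to B(H)$ be normal, and let $\xi\in H$.
Then $\|T(x)\xi\|+\|T(x)^*\xi\|\to0$ as $\|x\|_2\to0$ with $\|x\|\leq1$.
This holds because the Mackey and strong$^*$ topologies agree on bounded sets \cite{Ake67}.
\end{enumerate}

\subsection{Normal parts}
Let $\fA$ be a weak$^*$ dense unital $C^*$-subalgebra of a von Neumann algebra $M$.
There is a central projection $c\in\fA^{**}$ with $\fA^{**}c=M$.
The map $\cN f=f(c\,\cdot)$ is a contractive $\fA$-bimodule projection of $\fA^*$ onto $M_*$, and $\|f\|=\|\cN f\|+\|f-\cN f\|$.
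Applying $\cN$ to the coefficients of a bounded map $T\colon\fA\to B(H)$ gives its {\sl normal part} $\cN T\colon M\to B(H)$.
This operation fixes normal maps and increases neither the norm nor the completely bounded norm.

\begin{lemma}\label{lem borel}
If $M_*$ is separable, then $\cN$ is a Borel map from $\fA^*$ with the weak$^*$ topology to $M_*$ with the norm topology.
\end{lemma}

\begin{proof}
Let $(f_n)$ be dense in $M_*$.
Then $\|\cN f-f_n\|=\|f-f_n\|-\inf_j\|f-f_j\|$, and the norm is weak$^*$ lower semicontinuous.
\end{proof}

\subsection{Free families}\label{subsec free}
Throughout, $N$ is a type $\mathrm{II}_1$ von Neumann algebra with separable predual, faithful normal tracial state $\tau$ and center $\cZ$.
Fix a free ultrafilter $\omega$ on $\mathbb N$ and let $N^\omega$ be the tracial ultrapower.
Let $E$ and $E_\cZ$ be the trace-preserving conditional expectations of $N^\omega$ onto $N$ and $\cZ$.
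Thus $E((x^{(\nu)})_\nu)$ is the weak$^*$ limit of $x^{(\nu)}$ along $\omega$, and $E_\cZ$ is tracial.
We apply $E$ to matrices entrywise and put $\|x\|_E=\|E(x^*x)\|^{1/2}$.

Let $(\ell_\lambda)_{\lambda\in\Lambda}$ be unitaries in $N^\omega$, which we call {\sl letters}.
A word
\[
 x_0\ell_{\lambda_1}^{\epsilon_1}x_1\cdots\ell_{\lambda_n}^{\epsilon_n}x_n
 \qquad(n\geq1,\ \epsilon_i=\pm1,\ x_i\in N)
\]
is {\sl reduced} if $E_\cZ(x_i)=0$ whenever $\lambda_i=\lambda_{i+1}$ and $\epsilon_i=-\epsilon_{i+1}$.
The family is {\sl free} if $\tau$, or equivalently $E$, vanishes on all reduced words.
This means that the von Neumann algebra $N_\Lambda$ generated by $N$ and the letters is the amalgamated free product $N*_\cZ(\cZ\bar\otimes L(\mathbb F_\Lambda))$.

\begin{theorem}[Popa \cite{Pop95,Pop14}]\label{thm popa}
The algebra $N^\omega$ contains free families of every finite size.
\end{theorem}

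The cited results give a family consisting of one unitary $u$.
When $N$ is not a factor, one applies \cite[Theorem 0.1]{Pop14} to $N^\omega\subseteq(N*L(\mathbb Z))^\omega$.
If $t\in N$ is a unitary with $E_\cZ(t^j)=0$ for all $j\neq0$, then $(u^jtu^{-j})_{j\geq1}$ is free.

Now fix a free family.
For $\Lambda'\subseteq\Lambda$, the letters outside $\Lambda'$ satisfy the definition of freeness with coefficients in $N_{\Lambda'}$.
Since $E_\cZ$ is tracial, they still do so if each of them is inverted or multiplied on both sides by unitaries of $N_{\Lambda'}$.
In particular, there are $E$-preserving automorphisms $\alpha_\theta$ of $N_\Lambda$, for $\theta\in\mathbb T^\Lambda$, which fix $N$ and send $\ell_\lambda$ to $\theta_\lambda\ell_\lambda$.
We write
\[
 x^{[\lambda]}=\int_{\mathbb T}\theta_\lambda^{-2}\alpha_\theta(x)\,d\theta_\lambda
 \qquad(\theta_{\lambda'}=1\text{ for }\lambda'\neq\lambda)
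\]
for the part of $x$ that has degree two in $\ell_\lambda$.

Let $P_\lambda^{\pm}$ be the projection of $L^2(N_\Lambda)$ onto the closed span of the reduced words with $x_0=1$ and first letter $\ell_\lambda^{\pm1}$.
These projections commute with $\cZ$.
The usual decomposition of $L^2(N_\Lambda)$ into spaces of reduced words gives
\begin{equation}\label{equ split}
 \ell_\lambda=P_\lambda^+\ell_\lambda+\ell_\lambda P_\lambda^-,\qquad
 P_\lambda^\epsilon xP_{\lambda'}^{\epsilon'}=
 \begin{cases}E_\cZ(x)P_\lambda^\epsilon,&(\lambda,\epsilon)=(\lambda',\epsilon'),\\0,&\text{otherwise},\end{cases}
\end{equation}
for $x\in N_{\Lambda\setminus\{\lambda,\lambda'\}}$.
Finally, suppose that $w$ and $w'$ are words in which every exponent is $+1$ and whose sequences of letters differ.
Cancelling one letter at a time shows that
\begin{equation}\label{equ orth}
 E(w^*w')=E(w'w^*)=0.
\end{equation}

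\section{Auxiliary results on dilations and random walks}\label{sec aux}

\subsection{Approximate dilations}
Closeness to a homomorphism does not pass easily to limits, so we work with a more flexible property.

\begin{definition}
Let $A$ be a unital $C^*$-algebra and $\phi\colon A\to B(H)$ a linear map.
A {\sl $(C,\delta)$-dilation} of $\phi$ consists of a unital $*$-representation $\rho\colon A\to B(\cK)$ and operators $J\colon H\to\cK$ and $L\colon\cK\to H$ of norm at most $C$ such that
\begin{equation}\label{equ dil}
 \|LJ-\phi(1)\|\leq C\delta,\qquad\|\rho(a)J-J\phi(a)\|\leq C\delta\|a\|\quad(a\in A).
\end{equation}
\end{definition}

\begin{lemma}\label{lem local}
Let $\phi\colon A\to B(H)$ be a bounded linear map on a unital $C^*$-algebra.
\begin{enumerate}[(i)]
\item Suppose that for every finite subset $F$ of the unit ball of $A$ there are $\rho_F,J_F,L_F$ as in the definition, except that $\rho_F$ is defined only on a unital $C^*$-subalgebra containing $F$ and \eqref{equ dil} is required only for $a\in F$.
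Then $\phi$ has a $(C,\delta)$-dilation.
\item Suppose that $A$ is a von Neumann algebra, $\phi$ is normal, and the restriction of $\phi$ to a weak$^*$ dense unital $C^*$-subalgebra $\fA$ has a $(C,\delta)$-dilation.
Then $\phi$ has a $(C+C^2,\delta)$-dilation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take the ultraproduct of the $\rho_F$ along a cofinal ultrafilter.
Put $J\xi=(J_F\xi)_F$, and let $L((\zeta_F)_F)$ be the weak limit of $L_F\zeta_F$.

(ii) Write $A=\fA^{**}c$ and extend $\rho$ normally to $\fA^{**}$.
Then
\[
 \|\rho(a)J-J\phi(ca)\|\leq C\delta\|a\|\qquad(a\in\fA^{**}).
\]
Taking $a=1-c$ gives $\|J-\rho(c)J\|\leq C\delta$.
Now restrict $\rho$ to $\fA^{**}c$ and replace $J$ by $\rho(c)J$.
\end{proof}

\begin{lemma}\label{lem hyperfinite}
Suppose $M$ is a von Neumann algebra generated by an increasing sequence of finite-dimensional unital $*$-subalgebras.
Then every normal $(K,\delta)$-map on $M$ has a $(C,\delta)$-dilation.
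\end{lemma}

\begin{proof}
By Lemma~\ref{lem local}, we may assume that $M$ is finite-dimensional.
Let $\cK$ be the space of linear maps $\zeta\colon M\to H$, with $\|\zeta\|^2=\int_{U(M)}\|\zeta(g)\|^2\,dg$.
The homomorphism given by $(\rho(a)\zeta)(x)=\zeta(xa)$ sends unitaries to unitaries, so it is a $*$-representation.
Put $(J\xi)(x)=\phi(x)\xi$ and $L\zeta=\int\phi(g^*)\zeta(g)\,dg$.
Then $\|J\|,\|L\|\leq K$, and both inequalities in \eqref{equ dil} hold with $C=1$.
\end{proof}

\subsection{A random walk with free paths}
Let $G$ be a subgroup of $U(N)$.
A {\sl simple word} is a formal product
\[
 w=\gamma_n\ell_{\lambda_n}^{\epsilon_n}\cdots\gamma_1\ell_{\lambda_1}^{\epsilon_1}
 \qquad(n\geq1,\ \epsilon_i=\pm1,\ \gamma_i\in G)
\]
in which $\lambda_1,\ldots,\lambda_n$ are distinct.
Note that its rightmost factor is a letter or the inverse of a letter.
Two simple words are {\sl disjoint} if they have no letter in common.
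If the letters are represented by sequences $(\ell_\lambda^{(\nu)})_\nu$ in $G$, substitution gives elements $w^{(\nu)}\in G$.

For a probability measure $\mu$ on $G$, let $X_n=s_n\cdots s_1$ and $X_n'=s_n'\cdots s_1'$, where all the steps are independent with law $\mu$.
A bounded function $f$ from $G\times G$ to a normed space is called {\sl convergent} if $f(X_n,X'_{n'})$ is Cauchy in mean as $n,n'\to\infty$.
Fix such a function, a finite set $\Lambda$ and an integer $R_0$.
We call $(g,h)\in G\times G$ {\sl $\beta$-good} if the following holds.
For every set of at most $R_0$ pairs $(w,w')$ of disjoint simple words in the letters indexed by $\Lambda$, there is a free family, represented by sequences in $G$, such that
\[
 \|f(w^{(\nu)}g,w'^{(\nu)}h)-f(g,h)\|\leq\beta
\]
for all these pairs and all large $\nu$.

\begin{proposition}\label{prop walk}
Every countable subset of $U(N)$ is contained in a countable subgroup $G$ that carries a probability measure $\mu$ with the following property.
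For every convergent $f$ and all $\Lambda$, $R_0$ and $\beta>0$, the probability that $(X_t,X_t')$ is $\beta$-good tends to $1$ as $t\to\infty$.
\end{proposition}

\begin{proof}
{\bf Step I.}
We construct $\mu$.
Enumerate the given set as $t_1,t_2,\ldots$.
Put $L_\nu=(\nu!)^3$ and $p_\nu=c\nu/L_\nu$, where $c$ is chosen so that $\sum_\nu p_\nu=1$.
Choose increasing finite subsets $F_\nu$ of the unit ball of $N$ whose union contains $\|\cdot\|_2$-dense subsets of the unit balls of $N$ and of $N\cap\ker E_\cZ$.

We choose unitaries $u_{\nu,j}\in N$, for $1\leq j\leq\nu L_\nu^2$, by recursion on $\nu$.
Consider tuples of at most $\nu$ formal products, each having $L_\nu$ factors taken from the $t_i^{\pm1}$ and $u_{i,j}^{\pm1}$ with $i\leq\nu$.
Call such a tuple {\sl $\nu$-admissible} if every product contains a factor $u_{\nu,j}^{\pm1}$ and no index $(\nu,j)$ occurs twice in the tuple.
There are finitely many admissible tuples.
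If $(u_{\nu,j})_j$ were a free family in $N^\omega$, each admissible tuple would be free.
Indeed, select one factor $u_{\nu,j}^{\pm1}$ in each product and regard the other factors as coefficients.
By Theorem~\ref{thm popa}, we can therefore choose the $u_{\nu,j}$ in $N$ so that $|\tau(w)|\leq1/\nu$ for every reduced word $w$ of length at most $\nu$ in an admissible tuple, with coefficients in $F_\nu$.

A step of the walk is drawn as follows.
Choose a level $\nu$ with probability $p_\nu$.
With equal probabilities take either $t_\nu$ or a uniformly chosen $u_{\nu,j}$, and then invert it with probability $1/2$.
This defines a symmetric measure $\mu$.
Let $G$ be the group generated by its support.

Let $\ell_\lambda^{(\nu)}$, for $\lambda\in\Lambda$, be independent products of $L_\nu$ steps.
For $\nu\geq|\Lambda|$, the probability that they do not form a $\nu$-admissible tuple is at most
\[
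 |\Lambda|L_\nu\sum_{i>\nu}p_i+|\Lambda|(1-p_\nu/2)^{L_\nu}+|\Lambda|^2/\nu,
\]
which tends to zero.
Any sequence of outcomes that is $\nu$-admissible for all large $\nu$ represents a free family.

{\bf Step II.}
Put
\[
 \osc(g,h)=\lim_{L\to\infty}\bE\|f(X_Lg,X_L'h)-f(g,h)\|.
\]
The limit exists because $f$ is convergent and the walks visit $g$ and $h$ with positive probability.
We claim that for disjoint simple words $w$ and $w'$,
\begin{equation}\label{equ osc}
 \limsup_{\nu\to\infty}\bE\|f(w^{(\nu)}g,w'^{(\nu)}h)-f(g,h)\|\leq\osc(g,h).
\end{equation}
Write $g$, $h$ and the coefficients of the two words as products of elements of the support of $\mu$.
Condition the first walk to begin with the steps that spell $g$, then to take $L_\nu$ unconstrained steps, then to spell $\gamma_1$, and so on.
Condition the second walk in the same way, using $h$ and $w'$.
This event has a positive probability that does not depend on $\nu$.

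The letters of $w$ and $w'$ are all distinct and $\mu$ is symmetric.
Hence the conditioned walks end at a pair distributed as $(w^{(\nu)}g,w'^{(\nu)}h)$.
After their first unconstrained stretches they are at a pair distributed as $(X_{L_\nu}g,X'_{L_\nu}h)$.
All four times involved are at least $L_\nu$.
Since $f$ is convergent, the conditional mean distance between the values of $f$ at these two pairs tends to zero.
This proves \eqref{equ osc}.

{\bf Step III.}
Suppose $\osc(g,h)<\beta/(2R_0)$.
By \eqref{equ osc} and Markov's inequality, for large $\nu$ the required inequalities hold simultaneously with probability at least $1/2$.
By Step I they hold for some admissible outcome, so $(g,h)$ is $\beta$-good.
Finally,
\[
 \bE\osc(X_t,X_t')=\lim_{L\to\infty}\bE\|f(X_{t+L},X'_{t+L})-f(X_t,X_t')\|
\]
tends to zero as $t\to\infty$.
\end{proof}

\section{A factorization theorem for unitary matrices}\label{sec rows}

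This section provides the substitute for a row of isometries.
We identify $M_k(M_m(N))$ with $M_d(N)$, where $d=km$.
Let $e_1,\ldots,e_d$ be the diagonal matrix units, and let $F\in M_d(\mathbb C)$ be the Fourier unitary, all of whose entries have modulus $d^{-1/2}$.

\subsection{Entries of products}
Suppose a free family contains letters $\ell_{t,s}$ indexed by $\Lambda_0=\{1,2,3\}\times\{1,\ldots,d\}$.
Put $D_t=\diag(\ell_{t,1},\ldots,\ell_{t,d})$.

\begin{lemma}\label{lem entry}
Let $w=x_0D_{t_1}x_1\cdots D_{t_j}x_j$, where the $x_i\in M_d(N)$ are unitaries and at least two of them equal $F$.
Then $\|e_swe_s\|\leq(j+1)/\sqrt d$ for every $s$.
\end{lemma}

\begin{proof}
Put $D_t^+=\diag(P^+_{t,s}\ell_{t,s})_s$ and $D_t^-=\diag(\ell_{t,s}P^-_{t,s})_s$.
By \eqref{equ split}, we have $D_t=D_t^++D_t^-$ and $D_t^-xD_{t'}^+=0$ for $x\in M_d(N)$.
Therefore
\[
 w=\sum_{i=0}^jw_i^+x_iw_i^-,\qquad
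 w_i^+=x_0D_{t_1}^+\cdots x_{i-1}D_{t_i}^+,\qquad
 w_i^-=D_{t_{i+1}}^-x_{i+1}\cdots D_{t_j}^-x_j.
\]
For $b\in M_d(N)$ put $\Delta(b)=\diag(E_\cZ(b_{ss}))_s$.
If $b\geq0$, then \eqref{equ split} gives
\[
 (D_t^+)^*bD_t^+\leq\Delta(b),\qquad D_t^-b(D_t^-)^*\leq\Delta(b).
\]
Thus $(w_i^+)^*e_sw_i^+\leq b_i$, where $b_0=e_s$ and $b_{l+1}=\Delta(x_l^*b_lx_l)$.
Each $b_l$ is diagonal, with central entries whose sum is $1$.
If $x_l=F$, then $b_{l+1}$ and all later terms equal $d^{-1}1$.
Hence $\|e_sw_i^+\|\leq d^{-1/2}$ if $F$ occurs among $x_0,\ldots,x_{i-1}$.
In the same way, $\|w_i^-e_s\|\leq d^{-1/2}$ if $F$ occurs among $x_{i+1},\ldots,x_j$.
For each $i$, at least one of these alternatives holds.
\end{proof}

\subsection{The factorization}
Let $G$ be a subgroup of $U(N)$.
A unitary in $M_d(N)$ is a {\sl $G$-unitary} if each of its entries is half the sum of four elements of $G$.
Every contraction in $N$ is half the sum of four unitaries.
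So any countable set of unitary matrices consists of $G$-unitaries once $G$ contains a suitable countable set.

A {\sl monomial} is a row of length $k$ with just one nonzero entry, of the form $b\otimes w$, where $b\in M_m(\mathbb C)$ is a contraction and $w$ is a simple word.
If $y$ is a formal sum of monomials and $S$ is a set of letters, then $y_S$ denotes the sum of those monomials of $y$ that contain every letter of $S$.

\begin{theorem}\label{thm rows}
Let $k\geq1$ and $0<\varepsilon\leq1$.
There are integers $m,p,R$ and finite sets $\Lambda_0\subseteq\Lambda$, depending only on $k$ and $\varepsilon$, with the following property.
For every $G$-unitary $a\in M_k(M_m(N))$ there are formal sums $y$ and $z$, each of at most $R$ monomials, such that for every free family $(\ell_\lambda)_{\lambda\in\Lambda}$ there is $v\in M_m(N_\Lambda)$ satisfying:
\begin{enumerate}[(i)]
\item $\|v\|\leq2$ and $\|vz-ya\|_E\leq\varepsilon$, and both $E(y^*y)$ and $E(z^*z)$ lie between $1-\varepsilon$ and $1$;
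\item the letters common to $y$ and $z$ belong to $\Lambda_0$, and the letters of $\Lambda_0$ have exponent $+1$ in $y$ and exponent $-1$ in $z$;
\item $\sum_{S\subseteq\Lambda_0}E(y_S^*y_S)\leq2^p$ and $\sum_{S\subseteq\Lambda_0}E(z_S^*z_S)\leq2^p$;
\item $\|v^{[\lambda]}\|\leq2^{-p}\varepsilon$ for every $\lambda\in\Lambda_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose integers $q\geq16k/\varepsilon^2$ and $n\geq32q/\varepsilon^2$, and put $p=6n$.
Choose $m$ so that $d=km$ satisfies $\sqrt d\geq2^pkp^3/\varepsilon$.
Let $\Lambda$ consist of $\Lambda_0=\{1,2,3\}\times\{1,\ldots,d\}$ and $2k$ further indices, whose letters we call $r_1,\ldots,r_k,r_1',\ldots,r_k'$.
Form the rows $r=(1_m\otimes r_j)_j$ and $r'=(1_m\otimes r_j')_j$, and put
\[
 u=D_3FD_2FD_1a,\qquad
 \sigma=\frac1{\sqrt n}\sum_{j=1}^nu^j,\qquad
 \chi=\frac1q\sum_{j=1}^qu^{n+j},\qquad v=r'\chi r^*.
\]
The matrix $u$ is unitary and $E(u^j)=0$ for $j\neq0$.
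Hence $\sigma$ and $\chi$ are normal, with $E(\sigma^*\sigma)=1$, $E(\chi^*\chi)=1/q$ and $\|\chi\|\leq1$.

{\bf Step I.}
We estimate $\|v\|$.
Write $r=r_++r_-$ according to the two terms in \eqref{equ split}, and similarly $r'=r_+'+r_-'$.
The entries of $r_+$ have orthogonal ranges, so $r_+$ is a contraction, and so is $r_+'$.
By \eqref{equ split},
\[
 r_-'\chi r_-^*=0,\qquad r_-\chi^*\chi r_-^*\leq k/q,\qquad r_-'\chi\chi^*(r_-')^*\leq k/q.
\]
It follows that $\|v\|\leq1+2\sqrt{k/q}\leq2$.

{\bf Step II.}
Since $u^{n+1}\sigma^*=\sigma$ and $\|u^j\sigma-\sigma\|_E^2=2j/n$ for $0\leq j\leq n$, we have $\|\chi\sigma^*-\sigma\|_E\leq\sqrt{2q/n}$.
Next, the $(j,j')$ entry of $(r^*r-1)\chi^*\chi(r^*r-1)$ is
\[
 \sum_{i\neq j,\ i'\neq j'}r_j^*r_i(\chi^*\chi)_{ii'}r_{i'}^*r_{j'}.
\]
Take the conditional expectation onto $M_m(N_{\Lambda_0})$.
By freeness, a term vanishes unless $i=i'$ and $j=j'$, in which case it gives $1/q$.
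Thus $\|\chi(r^*r-1)\sigma^*\|_E\leq\sqrt{k/q}$.
Also, $E(x^*r'^*r'x)=E(x^*x)$ whenever $x$ does not involve the letters $r_j'$, and the analogous identity holds for $r$.
Therefore
\begin{equation}\label{equ pre}
 \|vr\sigma^*-r'\sigma\|_E=\|\chi r^*r\sigma^*-\sigma\|_E\leq\sqrt{k/q}+\sqrt{2q/n}\leq\varepsilon/2.
\end{equation}

{\bf Step III.}
Expanding each factor $D_t=\sum_se_s\ell_{t,s}$ writes $u^j$ as a sum of terms, one for each choice of a letter in every diagonal factor.
Call these terms {\sl paths}.
Distinct paths are orthogonal in the sense of \eqref{equ orth}.
For $j\leq2n$ there are at most $p$ diagonal factors.

Mark two occurrences of the same $D_t$, so that $u^j=w_2D_tw_1D_tw_0$.
The paths that use $\ell_{t,s}$ at both marked places have sum
\[
 T_s=w_2D_te_sw_1e_sD_tw_0.
\]
The product $w_1$ contains $F$ at least twice, so $\|e_sw_1e_s\|\leq p/\sqrt d$ by Lemma~\ref{lem entry}.
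Hence
\begin{equation}\label{equ marked}
 \sum_sT_s^*T_s\leq p^2/d,\qquad\sum_sT_sT_s^*\leq p^2/d.
\end{equation}
Let $\sigma_0$ be the part of $\sigma$ formed by the paths without a repeated letter.
There are at most $p^2$ markings.
By \eqref{equ marked} and orthogonality, both $\|\sigma-\sigma_0\|_E$ and $\|\sigma^*-\sigma_0^*\|_E$ are at most $p^2/\sqrt d\leq\varepsilon/6$.

Define
\[
 y=r'\sigma_0a^*,\qquad z=r\sigma_0^*.
\]
The rightmost factor of $u^ja^*$ is $D_1$, and that of $u^{-j}$ is $D_3^*$.
After expanding the remaining entries of $a$ and $a^*$ in elements of $G$, we obtain $y$ and $z$ as sums of monomials, whose number is bounded in terms of $k$, $m$ and $n$.
Property (ii) is clear.
Property (i) follows from Step I, \eqref{equ pre}, the bounds on $\sigma-\sigma_0$ and orthogonality.
A path contributes to $y_S$ or $z_S$ for at most $2^p$ sets $S$, which gives (iii).

For (iv), let $\lambda=(t,s)$.
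A path that uses $\ell_\lambda$ exactly twice occurs in $T_s$ for exactly one marking of $D_t$.
So $(u^j)^{[\lambda]}$ is the sum of $T_s^{[\lambda]}$ over these markings, and it has norm at most $p^3/\sqrt d$.
Since $\|r\|=\|r'\|=\sqrt k$, we get $\|v^{[\lambda]}\|\leq kp^3/\sqrt d\leq2^{-p}\varepsilon$.
\end{proof}

\section{Approximately multiplicative maps and complete boundedness}\label{sec cb}

In this section $M$ is a von Neumann algebra with separable predual, $H$ is separable, and $\phi\colon M\to B(H)$ is a normal $(K,\delta)$-map.
We treat one matrix size at a time.

\subsection{Properly infinite algebras}

\begin{lemma}\label{lem infinite}
Suppose $M$ is properly infinite and $k\geq1$.
Then there is a linear map $\psi$ with $\|\psi-\phi\|\leq2K\delta$ and $\|\psi^{(k)}\|\leq K^3$.
\end{lemma}

\begin{proof}
Let $r$ be a row of $k$ isometries in $M$ with $rr^*=1$.
Put $y=ru$ and $z=ru'$, where $u$ and $u'$ are independent Haar distributed scalar unitary matrices.
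Define
\[
 \psi(x)=\bE\,\phi(y_i^*)\phi(y_ixz_j^*)\phi(z_j).
\]
This does not depend on $i$ or $j$, and $\|\psi-\phi\|\leq2K\delta$ by \eqref{equ three}.
For $a\in M_k(M)$, invariance under diagonal unitaries gives
\[
 \psi(a_{ij})=\bE\,\phi(y_i^*)\phi(yaz^*)\phi(z_j).
\]
The same invariance gives $\bE\|\sum_j\phi(z_j)\xi_j\|^2\leq K^2\sum_j\|\xi_j\|^2$, and likewise for $\sum_i\phi(y_i^*)^*\eta_i$.
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Algebras of type $\mathrm{II}_1$}\label{subsec II}
Suppose $M$ is of type $\mathrm{II}_1$.
Given $k$ and $\varepsilon$, we make the following choices.
Take $m,p,R,\Lambda_0,\Lambda$ from Theorem~\ref{thm rows} and write $M=M_m(\mathbb C)\otimes N$, so that $M^\omega=M_m(N^\omega)$.
Fix a countable $\|\cdot\|_2$-dense set $\mathcal U$ of unitaries in $M_k(M)$.
Take $(G,\mu)$ from Proposition~\ref{prop walk} so that $\mathcal U$ consists of $G$-unitaries, and put $R_0=R^2+2R$.
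The algebra $\fA=M_m(\mathbb C)\otimes C^*(G)$ is separable and weak$^*$ dense in $M$.

\begin{proposition}\label{prop finite}
Suppose $M$ is of type $\mathrm{II}_1$ and $k\geq1$.
Then there is a linear map $\psi$ with $\|\psi-\phi\|\leq2K\delta$ and $\|\psi^{(k)}\|\leq8K^3$.
\end{proposition}

\begin{proof}
Make the above choices with $\varepsilon=1/k$.

{\bf Step I.}
Consider triples $\mathbf T=(\Phi,Q_1,Q_2)$, where $\Phi$ is a bounded trilinear map and $Q_1,Q_2$ are bounded bilinear maps on $\fA$, all with values in $B(H)$.
For $g,h\in U(\fA)$, let $\mathbf T^{g,h}$ be the triple
\[
 \Phi(yg^*,gxh^*,hz),\qquad Q_1(xg^*,gz),\qquad Q_2(xh^*,hz).
\]
Then $(\mathbf T^{s,s'})^{g,h}=\mathbf T^{sg,s'h}$.
Let $\mathcal C$ be the closed convex hull, in the pointwise weak$^*$ topology, of the orbit of the triple
\[
 \phi(y)\phi(x)\phi(z),\qquad\phi(x)\phi(z^*)^*,\qquad\phi(x^*)^*\phi(z).
\]
The set $\mathcal C$ is compact, metrizable and invariant.
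Each of its members has the following properties.
\begin{enumerate}[(a)]
\item $\|\Phi\|\leq K^3$, $\|Q_1\|,\|Q_2\|\leq K^2$, and $\|\Phi(1,x,1)-\phi(x)\|\leq2K\delta\|x\|$.
\item For all finite families $y_i,z_j\in\fA$ and $\xi_j,\eta_i\in H$, the norm of the functional $\sum_{i,j}\langle\Phi(y_i^*,\cdot,z_j)\xi_j,\eta_i\rangle$ is at most
\[
 \frac K2\sum_{i,j}\langle Q_1(y_i^*,y_j)\eta_j,\eta_i\rangle
 +\frac K2\sum_{i,j}\langle Q_2(z_i^*,z_j)\xi_j,\xi_i\rangle.
\]
\item The maps $Q_1(\cdot,1)$ and $Q_2(\cdot,1)$ extend normally to $M$.
\end{enumerate}
Indeed, (a) and (b) are closed convex conditions, and they hold on the orbit by \eqref{equ three} and the Cauchy--Schwarz inequality.
By (F3), the coefficients of the maps in (c) are $\|\cdot\|_2$-continuous on the unit ball, uniformly over the orbit.
This gives (c).

Averaging in $g$, or in $h$, against $\mu$ or against Haar measure on $U(M_m(\mathbb C))$ gives four commuting continuous affine maps of $\mathcal C$.
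By the Markov--Kakutani theorem they have a common fixed point $\mathbf T=(\Phi,Q_1,Q_2)$.
Its components are {\sl balanced}, in the sense that a factor from $M_m(\mathbb C)$ can be moved between adjacent arguments.

{\bf Step II.}
Let $\Sigma_{n,n'}$ be the $\sigma$-algebra generated by the first $n$ steps of $X$ and the first $n'$ steps of $X'$.
Then $\mathbf T^{X_n,X'_{n'}}$ is a martingale with values in $\mathcal C$.
Along $n=n'$ it converges almost surely to a random balanced triple $\mathbf T_\infty\in\mathcal C$, and
\[
 \mathbf T^{X_n,X'_{n'}}=\bE[\mathbf T_\infty\mid\Sigma_{n,n'}].
\]
For fixed $n$ and $n'$, it follows that $\mathbf T^{X_{n+t},X'_{n'+t}}\to\mathbf T_\infty$ almost surely as $t\to\infty$.
Hence
\begin{equation}\label{equ shift}
 \mathbf T_\infty=(\mathbf T_\infty')^{X_n,X'_{n'}},
\end{equation}
where $\mathbf T_\infty'$ is built from the later steps.
It has the law of $\mathbf T_\infty$ and is independent of $\Sigma_{n,n'}$.

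We need convergence in the norm of $M_*$.
To obtain it, let $\Phi_\infty$ be the first component of $\mathbf T_\infty$, take its normal part in the middle variable, and put
\[
 \Psi=\bE\,\cN\Phi_\infty.
\]
By Lemma~\ref{lem borel}, the coefficients of this expression are Bochner integrals in $M_*$.
The map $\Psi$ is balanced and normal in its middle variable.
Since $\cN$ is a linear contraction that fixes $\phi$, the triple $(\Psi,Q_1,Q_2)$ satisfies (a) and (b).
For $g,h\in G$, define normal maps on $M$ by
\[
 \psi_{g,h}(x)=\Psi(g^*,gxh^*,h),\qquad q^1_g(x)=Q_1(xg^*,g),\qquad q^2_h(x)=Q_2(xh^*,h).
\]
Since $\cN$ is a bimodule map, \eqref{equ shift} gives
\begin{equation}\label{equ closed}
 \psi_{X_n,X'_{n'}}=\bE[\cN\Phi_\infty(1,\cdot,1)\mid\Sigma_{n,n'}].
\end{equation}
Put $\psi=\psi_{1,1}$.
Then $\|\psi-\phi\|\leq2K\delta$, and $\psi=\bE\,\psi_{X_t,X_t'}$ for every $t$.

Fix $a\in\mathcal U$ and unit vectors $\xi,\eta\in H^k$.
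Let $f(g,h)$ be the tuple of the $3k^2$ functionals
\[
 \langle\psi_{g,h}(\cdot)\xi_j,\eta_i\rangle,\qquad
 \langle q^1_g(\cdot)\eta_j,\eta_i\rangle,\qquad
 \langle q^2_h(\cdot)\xi_j,\xi_i\rangle
\]
in $M_*$, with the maximum norm.
By \eqref{equ closed} and (c), the variables $f(X_n,X'_{n'})$ are the conditional expectations of one Bochner integrable variable.
Hence $f$ is convergent.

{\bf Step III.}
We claim that if $(g,h)$ is $\beta$-good for $f$, then
\begin{equation}\label{equ claim}
 |\langle\psi_{g,h}^{(k)}(a)\xi,\eta\rangle|\leq8K^3+O(\beta).
\end{equation}
Here and below, the constant in $O(\beta)$ depends only on $k$ and $K$.

Apply Theorem~\ref{thm rows} to the $G$-unitary $gah^*$ to obtain $y$ and $z$.
List all disjoint pairs consisting of a word of $y$ and a word of $z$.
Add to the list each word of $y$ paired with $r_1$, and $r_1'$ paired with each word of $z$.
Choose a free family for this list as in the definition of $\beta$-goodness, and let $v$ be the element given by the theorem.

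Let $y'$ and $z'$ be formal linear combinations of the monomials of $y$ and $z$, respectively.
Define two functionals of $x=(x^{(\nu)})_\nu\in\ell^\infty(\mathbb N,M)$ by
\begin{align*}
 \Gamma_1(y',z')(x)&=\lim_{\nu\to\omega}\sum_{i,j}\big\langle\Psi\big((y_i'^{(\nu)}g)^*,x^{(\nu)},z_j'^{(\nu)}h\big)\xi_j,\eta_i\big\rangle,\\
 \Gamma_0(y',z')(x)&=\big\langle\psi_{g,h}^{(k)}\big(g^*E(y'^*xz')h\big)\xi,\eta\big\rangle.
\end{align*}
For $b,b'\in M_m(\mathbb C)$ and $w,w'\in G$, balancedness gives
\begin{align}
 \Psi\big((bwg)^*,x,b'w'h\big)&=\psi_{wg,w'h}\big((bwg)^*x\,b'w'h\big),\label{equ bal1}\\
 Q_1(x,bwg)=q^1_{wg}(xbwg),&\qquad Q_2(x,b'w'h)=q^2_{w'h}(xb'w'h).\label{equ bal2}
\end{align}
By \eqref{equ bal1},
\begin{equation}\label{equ disjoint}
 \|\Gamma_1(y',z')-\Gamma_0(y',z')\|\leq\beta
 \quad\text{if $y'$ and $z'$ are monomials with disjoint words.}
\end{equation}
Suppose now that the coefficients of $y'$ and $z'$ have modulus at most one.
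By (b) and \eqref{equ bal2},
\begin{equation}\label{equ G1}
\begin{split}
 \|\Gamma_1(y',z')\|\leq{}&\frac K2\operatorname{Re}\big\langle(q_g^1)^{(k)}\big(g^*E(y'^*y')g\big)\eta,\eta\big\rangle\\
 &+\frac K2\operatorname{Re}\big\langle(q_h^2)^{(k)}\big(h^*E(z'^*z')h\big)\xi,\xi\big\rangle+O(\beta).
\end{split}
\end{equation}
The functional $b\mapsto\langle\psi_{g,h}^{(k)}(g^*bh)\xi,\eta\rangle$ on $M_k(M)$ has norm at most $kK^3$.
Its polar decomposition gives positive functionals $\rho_1,\rho_2$ of norm at most $kK^3$ such that
\begin{equation}\label{equ G0}
 \|\Gamma_0(y',z')\|\leq\tfrac12\rho_1(E(y'^*y'))+\tfrac12\rho_2(E(z'^*z')).
\end{equation}

Since $M^\omega$ is a $C^*$-quotient of $\ell^\infty(\mathbb N,M)$, there is a contractive linear projection $\Pi$ of $\ell^\infty(\mathbb N,M)^*$ onto $(M^\omega)^*$.
It fixes each $\Gamma_0(y',z')$.
For $S\subseteq\Lambda_0$ and $\theta\in\mathbb T^\Lambda$, put
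\[
 \Gamma_{S,\theta}=\Pi\big(\Gamma_1(\alpha_\theta y_S,\alpha_\theta z_S)-\Gamma_0(\alpha_\theta y_S,\alpha_\theta z_S)\big),
\]
where $\alpha_\theta$ multiplies each monomial by the appropriate scalar.
By inclusion and exclusion, $\sum_S(-1)^{|S|}\Gamma_{S,\theta}$ involves only pairs of monomials with disjoint words.
Its norm is therefore $O(\beta)$ by \eqref{equ disjoint}.
On the other hand, \eqref{equ G1}, \eqref{equ G0} and Theorem~\ref{thm rows}(iii) give
\[
 \sum_S\|\Gamma_{S,\theta}\|\leq2^{p+1}kK^3+O(\beta).
\]

For each nonempty $S$, choose $\lambda\in S$.
By Theorem~\ref{thm rows}(ii), the functional $\Gamma_{S,\theta}$ depends on $\theta_\lambda$ only through the factor $\theta_\lambda^{-2}$.
Hence
\[
 \int\Gamma_{S,\theta}(\alpha_\theta v)\,d\theta=\int\Gamma_{S,\theta}(\alpha_\theta v^{[\lambda]})\,d\theta.
\]
Using Theorem~\ref{thm rows}(iv) and $\varepsilon=1/k$, we conclude that
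\[
 \Big|\int\Gamma_{\emptyset,\theta}(\alpha_\theta v)\,d\theta\Big|\leq2K^3+O(\beta).
\]
By \eqref{equ G1} and Theorem~\ref{thm rows}(i),
\[
 \|\Gamma_1(\alpha_\theta y,\alpha_\theta z)\|\leq K^3(1+k\varepsilon)+O(\beta)=2K^3+O(\beta).
\]
The number $\Gamma_0(\alpha_\theta y,\alpha_\theta z)(\alpha_\theta v)$ does not depend on $\theta$, and $\|v\|\leq2$.
It follows that $|\Gamma_0(y,z)(v)|\leq6K^3+O(\beta)$.
Finally, Theorem~\ref{thm rows}(i) gives $\|E(y^*vz)-gah^*\|\leq2\varepsilon$.
So $\Gamma_0(y,z)(v)$ differs from $\langle\psi_{g,h}^{(k)}(a)\xi,\eta\rangle$ by at most $2K^3$.
This proves \eqref{equ claim}.

{\bf Step IV.}
Take $(g,h)=(X_t,X_t')$ and average.
By Proposition~\ref{prop walk}, letting $t\to\infty$ and then $\beta\to0$ gives $|\langle\psi^{(k)}(a)\xi,\eta\rangle|\leq8K^3$.
The map $\psi$ does not depend on $a$, $\xi$ or $\eta$.
By normality the bound holds for every unitary $a\in M_k(M)$, and the Russo--Dye theorem completes the proof.
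\end{proof}

\begin{theorem}\label{thm cb}
Suppose $M$ is properly infinite or of type $\mathrm{II}_1$.
Then there is a normal map $\psi\colon M\to B(H)$ with $\|\psi\|_{\cb}\leq8K^3$ and $\|\psi-\phi\|\leq2K\delta$.
\end{theorem}

\begin{proof}
Take a pointwise weak$^*$ cluster point, as $k\to\infty$, of the maps given by Lemma~\ref{lem infinite} or Proposition~\ref{prop finite}.
Then pass to its normal part.
\end{proof}

\section{Approximately multiplicative maps and representations}\label{sec rep}

The map $\psi$ of Theorem~\ref{thm cb} has bounded amplifications, but we do not know that their defects are small.
A second average deals with this.
We assume $\delta\leq1$ in this section.

\subsection{Construction of the dilation}
Let $M$, $\phi$ and $\psi$ be as in Theorem~\ref{thm cb}.
Then $\df(\psi)\leq C\delta$.
Write $\psi=V\pi(\cdot)W$ as in (F1), with $\pi$ normal on a separable space $\cK$.
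We omit $\pi$ from the notation and let operators on $\cK$ act diagonally on $\cK^k$.

Let $\cD$ be the weak$^*$ closed convex hull of the operators $s^*WVs$, where $s$ runs over the isometries of $M$.
For contractions $x,x'\in M$ we have
\[
 Vx(1-s^*WVs)x'W=\psi(xx')-\psi(xs^*)\psi(sx')\approx0.
\]
Multiplying by operators $s^*W$ and $Vs$ on the outside, and passing to convex combinations and limits in one variable at a time, we obtain
\begin{equation}\label{equ band}
 Z_1x(1-Z_2)x'Z_3\approx0,\qquad Z_1x(1-Z_2^2)x'Z_3\approx0
\end{equation}
for all $Z_1\in\cD\cup\{V\}$, $Z_2\in\cD$ and $Z_3\in\cD\cup\{W\}$.
The second relation follows from the first because $1-Z_2^2=(1-Z_2)+Z_2(1-Z_2)$.

\begin{lemma}\label{lem second}
For every $k\geq1$ and $0<\varepsilon\leq1$ there is $Y\in\cD$ such that
\[
 \|Y^2a^*(1-Y^2)aY^2\|\leq C(\delta+\varepsilon)
\]
for every unitary $a\in M_k(M)$.
\end{lemma}

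\begin{proof}
(i) Suppose $M$ is properly infinite, and let $r=(r_1,\ldots,r_k)$ be as in Lemma~\ref{lem infinite}.
By averaging, there is $Z\in\cD$ that commutes with all $r_ir_j^*$.
Then $Y=r_1^*Zr_1$ belongs to $\cD$ and $Zr=rY$.
With $v=rar^*$, the operator to be estimated is $r^*Z^2v^*(1-Z^2)vZ^2r$, and \eqref{equ band} applies.

(ii) Suppose $M$ is of type $\mathrm{II}_1$, and make the choices of Section~\ref{subsec II} for $k$ and $\varepsilon$.
By the Markov--Kakutani theorem there is $Z\in\cD$ that commutes with $M_m(\mathbb C)$ and satisfies $\sum_s\mu(s)s^*Zs=Z$.
Give $B(\cK)$ the norm $\sum_n2^{-n}(\|T\zeta_n\|+\|T^*\zeta_n\|)$, where $(\zeta_n)$ is dense in the unit ball of $\cK$.
By the convergence theorem for Hilbert space valued martingales, $f(g,h)=g^*Zg$ is convergent, and $X_t^*ZX_t$ converges almost surely in the strong$^*$ topology.
By Proposition~\ref{prop walk}, we can fix a sample on which this convergence holds and on which, for every $\beta>0$, the pair $(X_t,X_t')$ is $\beta$-good for infinitely many $t$.
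Let $Y\in\cD$ be the limit on this sample.

Fix $a\in\mathcal U$ and unit vectors $\xi,\eta\in\cK^k$.
Let $\Xi$ be the finite set consisting of $\xi$, $Y\xi$, $aY^2\xi$, $YaY^2\xi$, $\eta$ and $Y^*\eta$.
Take $g=X_t$ from a $\beta$-good pair on our sample.
Apply Theorem~\ref{thm rows} to $gag^*$.
Choose the free family by $\beta$-goodness, pairing each word of the two rows with a letter that does not occur in it.
Multiply both rows on the right by $g$, and call the results $y$ and $z$.
Then
\[
 \|v\|\leq2,\qquad\|vz-ya\|_E\leq\varepsilon,\qquad1-\varepsilon\leq E(y^*y)\leq1,\qquad E(z^*z)\leq1.
\]

For $b\in M_m(\mathbb C)$ and $w\in G$ we have
\[
 Zbwg-bwgY=bwg\big((wg)^*Z(wg)-Y\big),
\]
and there is a similar identity for $Z^*$ and $Y^*$.
The number of monomials is at most $R$.
So if $\beta$ is small and $t$ is large, then for all large $\nu$, all $\zeta\in\Xi$ and $x\in\{y,z\}$,
\begin{equation}\label{equ inter}
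 \|Zx^{(\nu)}\zeta-x^{(\nu)}Y\zeta\|\leq\varepsilon,\qquad
 \|Z^*x^{(\nu)}\zeta-x^{(\nu)}Y^*\zeta\|\leq\varepsilon.
\end{equation}
Since $\pi$ is normal, we also have
\begin{equation}\label{equ weak}
 \lim_{\nu\to\omega}\langle x^{(\nu)}\zeta,x'^{(\nu)}\zeta'\rangle=\langle E(x'^*x)\zeta,\zeta'\rangle
\end{equation}
for any rows $x,x'$ over $M^\omega$ and any $\zeta,\zeta'\in\cK^k$.

Represent $v$ by a sequence with $\|v^{(\nu)}\|\leq2$.
By \eqref{equ band} and \eqref{equ weak},
\[
 \lim_{\nu\to\omega}\big|\big\langle(1-Z^2)v^{(\nu)}Z^2z^{(\nu)}\xi,\ v^{(\nu)}(Z^*)^2z^{(\nu)}\eta\big\rangle\big|\leq C\delta.
\]
By \eqref{equ inter} and $\|vz-ya\|_E\leq\varepsilon$, the two vectors in this inner product are, in the limit, within $C\varepsilon$ of
\[
 y^{(\nu)}(1-Y^2)aY^2\xi\quad\text{and}\quad y^{(\nu)}a(Y^*)^2\eta.
\]
Another use of \eqref{equ weak} gives $|\langle Y^2a^*(1-Y^2)aY^2\xi,\eta\rangle|\leq C(\delta+\varepsilon)$.
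The operator $Y$ does not depend on $a$, $\xi$ or $\eta$, and $\mathcal U$ is strongly dense in the unitary group.
The lemma follows.
\end{proof}

\begin{proposition}\label{prop dil}
Under the hypotheses of Theorem~\ref{thm cb}, the map $\phi$ has a $(C,\delta)$-dilation.
\end{proposition}

\begin{proof}
Let $Y_k$ be given by Lemma~\ref{lem second} with $\varepsilon=1/k$.
Replace $\cK$ by its Hilbert space ultrapower, with the diagonal action of $M$.
Compose $W$ with the diagonal embedding and $V$ with the weak limit map, and put $T=(Y_k^2)_k$.
Then $Ta^*(1-T)aT\approx0$ for unitary matrices $a$ over $M$ of every size.
By \eqref{equ band}, for every contraction $x\in M$,
\begin{equation}\label{equ T}
 T^2\approx T,\qquad VT^2W\approx\psi(1),\qquad TxTW\approx TxW\approx TW\psi(x).
\end{equation}

Let $u,w\in M_j(M)$ be unitaries, and consider the unitary
\[
 a=\frac1{\sqrt2}\begin{pmatrix}u^*&w\\1&-uw\end{pmatrix}.
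\]
The upper right corner of $2Ta^*(1-T)aT$ is $Tu(1-T)wT-T(1-T)uwT$.
Hence $Tu(1-T)wT\approx0$, uniformly in $j$.
By the Russo--Dye theorem, the same holds for all contractions $u,w\in M_j(M)$.

Fix contractions $b_1,\ldots,b_n\in M$ and put $B=\diag((1-T)b_iT)_i$.
By the preceding paragraph, the map $x\mapsto TxB$ on $M_n(M)$ has completely bounded norm at most $C\delta$.
By (F1), it equals $V_1\rho(\cdot)W_1$ for a unital $*$-representation $\rho$ on a space $\cK_1$, with $\|V_1\|\leq1$ and $\|W_1\|\leq C\delta$.
The subspace
\[
 \mathcal L=\overline{\operatorname{span}}\{(\rho(x)W_1\zeta,-xB\zeta)\colon x\in M_n(M),\ \zeta\in\cK^n\}
\]
of $\cK_1\oplus\cK^n$ reduces the action of $M_n(M)$.
Let $P\zeta$ be the orthogonal projection of $(0,\zeta)$ onto $\mathcal L^\perp$.
Then $P$ is a contractive intertwiner, so $|P|$ is the diagonal amplification of a contraction $S_0$ that commutes with $M$.

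Since $(W_1\zeta,-B\zeta)\in\mathcal L$, we have $\|PB\|\leq C\delta$.
Thus $S_0(1-T)b_iT\approx0$ for every $i$.
The row $(V_1,T)$ vanishes on $\mathcal L$, so $\|T\zeta\|\leq C\|P\zeta\|$.
Hence $T=L_0S_0$ for some $L_0$ with $\|L_0\|\leq C$.
Put $J=S_0TW$ and $L=VL_0$.
By \eqref{equ T},
\[
 LJ=VT^2W\approx\phi(1),\qquad b_iJ=S_0b_iTW\approx S_0Tb_iTW\approx J\phi(b_i).
\]
Now apply Lemma~\ref{lem local}(i).
\end{proof}

\begin{corollary}\label{cor dil}
Every $(K,\delta)$-map from a unital $C^*$-algebra $A$ into $B(H)$ has a $(C,\delta)$-dilation, with no restriction on $A$ or $H$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem local}(i), we may assume that $A$ is separable.
Then $H$ is a direct sum of separable subspaces that reduce $\phi(A)$, so we may also assume that $H$ is separable.
The normal extension of $\phi$ to $A^{**}$ is again a $(K,\delta)$-map.
Its coefficients span a separable subspace of $A^*$.
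Hence it factors through a central summand $M$ of $A^{**}$ with separable predual, and it suffices to dilate $\phi$ on $M$.

Write $M=Mc_1\oplus Mc_2\oplus Mc_3$, where the summands are finite of type $\mathrm I$, of type $\mathrm{II}_1$, and properly infinite.
Lemma~\ref{lem hyperfinite} and Proposition~\ref{prop dil} give dilations $(\rho_i,J_i,L_i)$ of the three restrictions.
For a contraction $x\in M$,
\[
 \rho_i(c_ix)J_i\approx J_i\phi(c_ix)\approx J_i\phi(c_i)\phi(x)\approx J_i\phi(x).
\]
So the direct sum of the $\rho_i$, the column $(J_i)_i$ and the row $(L_i)_i$ form a dilation of $\phi$.
\end{proof}

\subsection{From dilations to representations}
We need a distance estimate that is due to \cite{OA26a}.
It also follows from the case $\delta=0$ of Corollary~\ref{cor dil}, and we include the deduction to keep the proof independent.

\begin{lemma}\label{lem distance}
There is a universal constant $C_0$ with the following property.
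If $\rho\colon A\to B(\cK)$ is a unital $*$-representation, then every bounded derivation $D$ relative to $\rho$ satisfies $\|D\|_{\cb}\leq C_0\|D\|$.
In particular, $D$ is inner, and $\dist(T,\rho(A)')\leq C_0\|[T,\rho(\cdot)]\|$ for every $T\in B(\cK)$.
\end{lemma}

\begin{proof}
Assume $\|D\|=1$.
Then $\phi=\left(\begin{smallmatrix}\rho&D\\0&\rho\end{smallmatrix}\right)$ is a unital $(2,0)$-map.
If $(\rho_1,J,L)$ is a $(C,0)$-dilation of $\phi$, then $\phi=L\rho_1(\cdot)J$, so $\|D\|_{\cb}\leq C^2$.
The remaining assertions follow from (F2).
\end{proof}

\begin{theorem}\label{thm main}
Suppose $A$ is a $C^*$-algebra and $\phi\colon A\to B(H)$ is linear with $\|\phi\|\leq K$.
Then there exist a $*$-homomorphism $\pi\colon A\to B(H)$ and an invertible $S\in B(H)$ such that
\[
 \|S\|\|S^{-1}\|\leq C\quad\text{and}\quad\|\phi-S^{-1}\pi(\cdot)S\|\leq C\df(\phi).
\]
In particular, $(A,B(H))$ is an AMNM pair.
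\end{theorem}

\begin{proof}
Put $\delta=\df(\phi)$.
We may assume that $\delta$ is smaller than any fixed positive constant depending on $K$, since otherwise $\pi=0$ suffices.
Passing to $A^{**}$, we may assume that $A$ is unital.
Let $(\rho,J,L)$ be given by Corollary~\ref{cor dil}, with $\rho$ acting on $\cK$.

Since $\phi(1)^2\approx\phi(1)$, the holomorphic functional calculus gives an idempotent $P\approx\phi(1)$.
For every contraction $a\in A$ we have $P\phi(a)\approx\phi(a)\approx\phi(a)P$.
Since $LJP\approx P$, the operator $J$ is bounded below by $1/C$ on $PH$.
Let $q$ be the orthogonal projection onto the closed subspace $JPH$.
From $\rho(a)JP\approx JP\phi(a)$ we obtain $(1-q)\rho(a)q\approx0$.
Applying this to $a$ and $a^*$ gives $[q,\rho(a)]\approx0$.

By Lemma~\ref{lem distance} and the functional calculus, there is an orthogonal projection $q'\in\rho(A)'$ with $q'\approx q$.
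Then $J'=q'J|_{PH}$ is an isomorphism of $PH$ onto $q'\cK$, and both $J'$ and its inverse have norm at most $C$.
The formula
\[
 \theta(a)=J'^{-1}\rho(a)J'P
\]
defines a homomorphism from $A$ into $B(H)$.
For a contraction $a$ we have $\rho(a)J'P=q'\rho(a)JP\approx J'P\phi(a)$.
Hence $\theta(a)\approx\phi(a)$.

Finally, let $S_1\xi=(J'P\xi,(1-P)\xi)\in q'\cK\oplus\ker P$.
Then $S_1$ is invertible, $\|S_1\|\|S_1^{-1}\|\leq C$, and $S_1\theta(\cdot)S_1^{-1}=\rho(\cdot)|_{q'\cK}\oplus0$.
Take $S=|S_1|$ and $\pi=S\theta(\cdot)S^{-1}$.
\end{proof}

The linear rate cannot be improved, since a map within $\varepsilon\leq1$ of a homomorphism and of norm at most $K$ has defect at most $C\varepsilon$.

\section{Liftings and approximate derivations}\label{sec app}

The first application is the lifting statement mentioned in the introduction.

\begin{corollary}
Let $A$ be a $C^*$-algebra and $\mathcal Q=\prod_nB(H_n)/\bigoplus_nB(H_n)$.
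Suppose that a homomorphism $\theta\colon A\to\mathcal Q$ has a bounded linear lifting.
Then it lifts to a bounded homomorphism, and it is similar in $\mathcal Q$ to a $*$-homomorphism.
\end{corollary}

\begin{proof}
Let $(\phi_n)$ be a bounded linear lifting, and fix $K\geq 1$ with $\|\phi_n\|\leq K$.
The hypothesis gives $\|\phi_n(a)\phi_n(b)-\phi_n(ab)\|\to0$ for each pair $a,b$.
We use the term lifting here in the uniform sense of the introduction, namely that this convergence is uniform on the unit ball, so that $\df(\phi_n)\to0$; no claim is made for liftings whose defects tend to zero only pointwise.
Theorem~\ref{thm main} gives $*$-homomorphisms $\pi_n$ and operators $S_n$, normalized by $\|S_n\|=1$, with $\|S_n^{-1}\|\leq C$ and $\|\phi_n-S_n^{-1}\pi_n(\cdot)S_n\|\to0$.
The sequence $(S_n^{-1}\pi_n(\cdot)S_n)_n$ is the required homomorphism, and $(S_n)_n$ gives the similarity.
\end{proof}

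In the second application the constant does not depend on the norm of the map.

\begin{corollary}
There is a universal constant $C_1$ with the following property.
Suppose $\pi\colon A\to B(H)$ is a unital $*$-representation and $D\colon A\to B(H)$ is a bounded linear map such that
\[
 \|D(ab)-\pi(a)D(b)-D(a)\pi(b)\|\leq\delta\|a\|\|b\|\qquad(a,b\in A).
\]
Then there exists $T\in B(H)$ with $\|D-[T,\pi(\cdot)]\|\leq C_1\delta$.
Consequently, the bounded Hochschild cohomology group $H^2(A,B(H))$ is Hausdorff.
\end{corollary}

\begin{proof}
For small $t>0$, the map $\phi_t=\left(\begin{smallmatrix}\pi&tD\\0&\pi\end{smallmatrix}\right)$ is a $(2,t\delta)$-map.
Theorem~\ref{thm main} gives a homomorphism $\theta_t$ with $\|\theta_t-\phi_t\|\leq C_1t\delta$, where $C_1$ is the constant for $K=2$.
Put $\rho=\pi\oplus\pi$.
The maps $D_t=(\theta_t-\rho)/t$ are uniformly bounded and satisfy
\[
 D_t(ab)-\rho(a)D_t(b)-D_t(a)\rho(b)=tD_t(a)D_t(b).
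\]
So any pointwise weak$^*$ cluster point as $t\to0$ is a derivation relative to $\rho$.
Its upper right corner is a derivation relative to $\pi$ that lies within $C_1\delta$ of $D$.
This derivation is inner by Lemma~\ref{lem distance}.
The estimate shows that the coboundary operator on bounded $1$-cochains has closed range, which is the last assertion.
\end{proof}

\end{document}
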